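\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cy}{\mathscr C}
\newcommand{\E}{\mathcal E}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\jx}{\langle x\rangle}

\title[Uniqueness outside a lower-dimensional set]{Uniqueness of cylindrical tangent flows outside a lower-dimensional set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Multiplicity one tangent flows modeled on round cylinders are unique, by a theorem of Colding-Minicozzi that was reproved by Ghosh. In this paper, we allow the cross-section to be any closed or asymptotically conical shrinker, or any regular minimal cone, with no assumption on its Jacobi fields. We show that if the tangent flows of a unit-regular Brakke flow have singular sets of dimension at most $m$, then they are unique outside a set of dimension at most $m-1$. When $m=1$, this set is countable. The dimension and codimension are arbitrary.
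\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Submanifolds $M_t^n\subset\R^N$ move by mean curvature if
\[
(\partial_tX)^\perp=H,
\]
where $H$ is the mean curvature vector. A closed solution becomes singular in finite time. By Huisken \cite{Hu}, Ilmanen \cite{Il} and White \cite{W97}, the parabolic rescalings about a space-time point subconverge, for $t<0$, to a self-similar flow $\mathcal M_S=(\sqrt{-t}\,S)_{t<0}$. This limit is called a tangent flow. The uniqueness problem asks whether $S$ depends on the subsequence.

We recall what is known in multiplicity one. Schulze \cite{Sc} proved uniqueness when $S$ is closed. Chodosh-Schulze \cite{CS} and Lee-Zhao \cite{LZ} proved it when $S$ is asymptotically conical. Colding-Minicozzi \cite{CM15,CM23} proved it for $\mathbb S^k_{\sqrt{2k}}\times\R^{n-k}$, and other proofs are due to Zhu \cite{Zh}, Ghosh \cite{Gh} and Bamler-Lai \cite{BL}. The preprint \cite{OA} treats the first singular time of closed embedded surfaces in $\R^3$.

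The results for other cylinders impose spectral conditions on the cross-section. Zhu \cite{Zh} treats closed cross-sections that are simply non-integrable. Fang-Han \cite{FH} treat minimal cones under stability, nonresonance and rigidity hypotheses. For Ricci flow, Li \cite{Li} recently removed such conditions when the cross-section is Einstein. For minimal submanifolds in a multiplicity one class, Simon \cite{S95} proved, with no spectral condition, that tangent cones are unique at almost every point of the top stratum.

The goal of this paper is a uniqueness theorem with no such conditions. By a \emph{flow} we mean an $n$-dimensional unit-regular integral Brakke flow in $\R^N$ with uniformly bounded area ratios. This includes the smooth flows of \cite{Gh}, and points at the final time are allowed. A point is \emph{singular} if its Gaussian density exceeds one. Tangent flows are considered only for $t<0$, and their singular sets are subsets of $\{t\le0\}$. The dimension of a set in space-time is its parabolic Hausdorff dimension.

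\begin{thm}\label{main}
Let $\mathcal M$ be a flow and let $0\le m\le n+1$ be an integer. Let $\mathcal S_m$ be the set of singular points of $\mathcal M$ at which every tangent flow has a singular set of dimension at most $m$. Then the tangent flow is unique at all points of $\mathcal S_m$ outside a set of dimension at most $m-1$. The exceptional set is countable if $m=1$, and empty if $m=0$.
\end{thm}

White's stratification \cite{W97} gives $\dim\mathcal S_m\le m$, and equality holds for the shrinking cylinder $\mathbb S^k\times\R^m$. So the theorem gains a full dimension, which is stronger than uniqueness almost everywhere.

We call $\Cy=\Sigma^k\times\R^m$ a \emph{shrinking cylinder} if $\Sigma$ is a smooth, properly embedded, non-planar shrinker that is closed or asymptotically conical. We call $C^k\times\R^l$ a \emph{static cylinder} if $k\ge1$ and $C$ is a non-planar stationary cone with smooth embedded link. Both have multiplicity one, and we use the same names for their rotations. These are the most symmetric tangent flows at points of $\mathcal S_m$. For shrinking cylinders we prove a pointwise statement, which only involves one sequence of scales.

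\begin{thm}\label{point}
Suppose that the rescalings of a flow about $(0,0)$ at scales $r_i\to0$ converge to $\mathcal M_\Cy$, where $\Cy=\Sigma\times\R^m$ is a shrinking cylinder. Assume one of the following.
\begin{enumerate}[label=\normalfont(\alph*)]
\item There are points $(r_iZ_{ij},r_i^2s_{ij})$, $1\le j\le m$, whose densities are at least that of $(0,0)$, such that the $s_{ij}$ are bounded and $Z_{i1},\dots,Z_{im}$ converge to linearly independent vectors.
\item $\Sigma$ is a round sphere.
\end{enumerate}
Then $\mathcal M_\Cy$ is the only tangent flow at $(0,0)$.
\end{thm}

Case (b) is the known theorem of \cite{CM15,CM23,Gh}. We include it because both cases follow from one criterion, Proposition~\ref{criterion}. We do not prove that the exceptional set is empty for $m\ge1$, and we do not treat cylinders of higher multiplicity. By taking products with $\R^{m-1}$, one sees that any improvement of the bound $m-1$ would give uniqueness at every point of $\mathcal S_1$.

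There are two main steps. The first is a {\L}ojasiewicz inequality near an arbitrary shrinking cylinder, with an error that vanishes to \emph{infinite order} as the flow approaches a self-similar product. As in Sz\'ekelyhidi \cite{Sz} and Ghosh \cite{Gh}, we compare the flow with surfaces modeled on Jacobi fields. Taylor expansions of such surfaces appear in \cite{Zh,BL}, and Li \cite{Li} uses a second order expansion that is analytic in the cross-section. We expand to all orders and look for no obstruction. Instead, commutative algebra provides an exponent that is independent of the order.

The second step deals with static cylinders. Following Simon \cite{S95}, we bound the excess at a point by the decrease of Gaussian area at nearby points. We then average this bound against a Frostman measure. If that measure has dimension greater than $m-1$, the bound applies at a positive proportion of scales, and this is enough for uniqueness.

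Section~\ref{prelim} contains the consequences of monotonicity that we need. In Section~\ref{graph} we write the flow as a graph on a large ball. The comparison surfaces are constructed in Section~\ref{comparison}, and the {\L}ojasiewicz inequalities are proved in Section~\ref{loj}. We prove both theorems in Section~\ref{argument}. The algebraic lemma is in the Appendix.

\section{Preliminaries}\label{prelim}

We identify a submanifold or an integral varifold with its area measure. Put
\[
\rho=(4\pi)^{-n/2}e^{-|X|^2/4},\qquad F(M)=\int\rho\,dM,\qquad \phi=H+\tfrac12X^\perp .
\]
The norms $\|\cdot\|$ and $\|\cdot\|_{H^2}$ are the $L^2$ and Sobolev norms with weight $\rho$. Constants may depend on the bound for the area ratios, which is fixed in every sequence below.

Let $\Theta(\bp,r)$ be the Gaussian density ratio at the space-time point $\bp$ and scale $r$. By Huisken's formula it decreases to the density $\Theta(\bp)$ as $r\downarrow0$. Comparing two heat kernels on the same time slice gives
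\begin{equation}\label{transfer}
\Theta(\bq,2r)\le\Theta(\bp,\lambda r)+C/\lambda
\end{equation}
if $\lambda\ge3$ and $\bq$ is within parabolic distance $r$ of $\bp$.

Unit-regularity means that the flow is smooth near each point of density one before the final time. It is preserved under limits \cite{SW}. We use White's regularity theorem \cite{W05} in the following form. There is $\epsilon_0>0$ such that, if the density ratios at scales up to $r$ are less than $1+\epsilon_0$ throughout a backward parabolic ball of radius $2r$, then the flow is smooth with multiplicity one in the ball of radius $r$, with scale invariant bounds on the curvature and all its derivatives. In particular, singular points have density at least $1+\epsilon_0$, and flows converge smoothly away from the singular set of their limit.

The rescaled flow about $(0,0)$ is the time $-e^{-\tau}$ slice, dilated by $e^{\tau/2}$. We denote it by $M_\tau$. The norm
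\[
\|M-M'\|_*=\sup\Big\{\int f\rho\,d(M-M'):\ |f|+|Df|\le1\Big\}
\]
metrizes weak convergence of measures with our area bound. If $a<b$ and $\Delta=F(M_a)-F(M_b)$, then
\begin{equation}\label{speed}
\int_a^b\|\phi\|^2d\tau\le\Delta,\qquad \|M_a-M_b\|_*\le\Delta+C\sqrt{(b-a)\Delta}.
\end{equation}
Both follow from Brakke's inequality $\frac d{d\tau}\int h\rho\le\int(Dh\cdot\phi-h|\phi|^2)\rho$, with $h=1$ and $h=1\pm f$.

Call $g\in C^2_c(\R^N)$ \emph{admissible} if $|g|+|Dg|+|D^2g|\le e^{-|X|^2}$. For an $m$-dimensional subspace $V$, define
\[
d_V(M)=\sup\Big\{\int\partial_eg\,dM:\ e\in V,\ |e|\le1,\ g\text{ admissible}\Big\},\qquad d(M)=\min_Vd_V(M).
\]
These functions are Lipschitz for $\|\cdot\|_*$, and $d_V(M)=0$ exactly when $M$ is invariant along $V$. Since $H$ is normal, the first variation formula for $g\,(Z+\lambda X)$ reads
\begin{equation}\label{firstvar}
\int\big(\partial_Zg+\lambda(X\cdot Dg+ng)\big)dM=\int(Dg-gH)\cdot(Z+\lambda X)^\perp dM .
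\end{equation}

The next lemma is a quantitative form of cone splitting; compare \cite{S95,CHN}. Write
\[
W(\bp,r)=\Theta(\bp,2r)-\Theta(\bp,r/2).
\]

\begin{lemma}\label{split}
Let $\bp=(0,0)$ and $\bq=(Z,s)$, with $|Z|\le1$ and $|s|\le\frac18$. Put $W=W(\bp,1)+W(\bq,1)$. Then, for every admissible $g$,
\begin{gather}
\int_{-1}^0\int|Z^\perp-2se^{\tau/2}H|^2e^{-|X|^2/3}\,dM_\tau\,d\tau\le CW,\label{split1}\\
\Big|\int\partial_Zg\,dM_0\Big|+\Big|s\int(X\cdot Dg+ng)\,dM_0\Big|\le CW^{1/2}.\label{split2}
\end{gather}
\end{lemma}

\begin{proof}
In the rescaled variables, the monotonicity formula at $\bq$ bounds the square integral of
\[
2(1+se^\tau)H+(X-e^{\tau/2}Z)^\perp=2\phi-e^{\tau/2}(Z^\perp-2se^{\tau/2}H)
\]
against a weight that is at least $ce^{-|X|^2/3}$. The formula at $\bp$ bounds that of $\phi$. This gives \eqref{split1}.

Take $\lambda=se^{\tau/2}$ and $M=M_\tau$ in \eqref{firstvar}. Since $(Z+\lambda X)^\perp=Z^\perp-2\lambda H+2\lambda\phi$, the right side has norm at most $CW^{1/2}$ in $L^1(-1,0)$. By \eqref{speed}, replacing $M_\tau$ by $M_0$ on the left costs at most $CW^{1/2}$. As $1$ and $e^{\tau/2}$ are linearly independent, \eqref{split2} follows.
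\end{proof}

Suppose that points $\bq_i$, rescaled about $\bp$ at scales $r_i\to0$, satisfy the bounds of the lemma and converge to $(Z,s)$, and that $W(\bq_i,r_i)\to0$. By \eqref{transfer}, the last condition holds if $\Theta(\bq_i)\ge\Theta(\bp)$. Then \eqref{split2} shows that every tangent flow $\mathcal M_S$ along these scales satisfies
\begin{equation}\label{spine}
S\text{ is invariant along }Z,\quad\text{and $S$ is a stationary cone if }s\ne0 .
\end{equation}

We say that $\Sigma$ is asymptotically conical if $\sqrt{-t}\,\Sigma$ converges to a cone as $t\uparrow0$, smoothly and with multiplicity one away from the origin. The closed case is that of the empty cone.

Fix $m\le n+1$. Call a shrinker $S$, for which $\mathcal M_S$ is a flow, \emph{bad} in either of the following cases.
\begin{itemize}
\item It is invariant along an $m$-plane $V$, and $\mathcal M_S$ has a singular point outside $V\times\{0\}$.
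\item It is a stationary cone invariant along an $(m-2)$-plane $V$, and it has a singular point outside $V$.
\end{itemize}

\begin{lemma}\label{structure}
The bad shrinkers form a closed set, and none occurs as a tangent flow at a point of $\mathcal S_m$. Let $S$ be a shrinker with $F(S)>1$ that is not bad. If it is invariant along an $m$-plane, it is a shrinking cylinder with that axis. If it is a stationary cone invariant along an $(m-2)$-plane, it is a static cylinder with that axis.
\end{lemma}

\begin{proof}
By translation and dilation, we can move the extra singular point of a bad shrinker to the unit sphere in $V^\perp\times(-\infty,0]$, or in $V^\perp$. Closedness then follows from upper semicontinuity of the density. The orbit of this point under the symmetries of $\mathcal M_S$ has dimension at least $m+1$, which gives the second claim. The last two claims follow from the regularity theorem, applied at all points with $t\le0$ outside $V\times\{0\}$, or outside $V\times(-\infty,0]$.
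\end{proof}

Neither kind of cylinder is invariant in a direction outside its axis, since its cross-section would then be a plane.

\section{Graphical representation}\label{graph}

Fix a shrinking cylinder $\Cy=\Sigma^k\times\R^m$. Write $X=(x,y)$ with $y\in\R^m$, and $\jx=(1+|x|^2)^{1/2}$. Then $|\nabla^jA|\le C_j\jx^{-1-j}$, and $X^\perp=-2H$ is bounded. Put
\[
\mathcal L=\Delta-\tfrac12\nabla_{X^T},\qquad Lu=\mathcal Lu+\tfrac12u+\langle u,A_{ij}\rangle A_{ij}.
\]
Let $u$ be a normal field with $|u|/\jx+|\nabla u|$ small. Denote by $\Phi(u)$ the normal field on $\Cy$ whose component normal to the graph of $u$ is the vector $\phi$ of that graph.

\begin{lemma}\label{operator}
We have $\Phi(u)=Lu+Q(u)$, where
\[
Q(u)=G_1(x,u/\jx,\nabla u)\nabla^2u+\jx^{-1}G_2(x,u/\jx,\nabla u).
\]
In their last two arguments, $G_1$ and $G_2$ are holomorphic on a fixed ball, and vanish at zero to first and second order respectively. Their $j$th covariant derivatives in $x$ are $O(\jx^{-j})$. If $u$ is independent of $y$, then $DQ(u)$ involves no derivatives in $y$.
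\end{lemma}

\begin{proof}
Let $B=I-\langle A,u\rangle$. The graph has metric $g_{ij}=(B^2)_{ij}+\langle\nabla_iu,\nabla_ju\rangle$. The projection along its tangent plane to the normal space of $\Cy$ is $Z\mapsto Z^\perp-\nabla_{B^{-1}Z^T}u$. We obtain $\Phi(u)$ by applying this projection to $g^{ij}D^2_{ij}(X+u)+\frac12(X+u)$. The stated form now follows from
\begin{align*}
D^2(X+u)&=A+\nabla^2u+A*\nabla u+(\nabla A+A*A)*u,\\
B^{-1}X^T&=X^T+B^{-1}\langle A(X^T,\cdot),u\rangle,
\end{align*}
and $A(X^T,\cdot)=2\nabla H=O(\jx^{-2})$. The same formulas show that $\Phi(u)$ is the sum of the corresponding operator on $\Sigma$, of $\mathcal L_yu$, and of terms at least quadratic in derivatives involving $y$. This gives the last claim.
\end{proof}

Since $|X+u|^2=|X^T|^2+|X^\perp+u|^2$, we also have
\begin{equation}\label{weight}
|X|^2-C\le|X+u|^2\le|X|^2+C+2|u|^2 .
\end{equation}

We consider sequences of rescaled flows $M^i_\tau$, defined for $-T_i\le\tau\le1$, such that
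\begin{equation}\label{hyp}
\begin{gathered}
M^i_0\to\Cy,\qquad \sigma_i:=e^{-T_i}\to0,\\
F(M^i_{-T_i})-F(M^i_0)\le\sigma_i,\qquad d(M^i_0)\le\sigma_i .
\end{gathered}
\end{equation}
We drop the index $i$. The planes that realize $d(M_0)$ converge to $\R^m$. After rotations tending to the identity, we assume that they equal $\R^m$. As in \cite{CIM}, we enlarge the graphical region by flowing forward from an earlier time.

\begin{lemma}\label{graphical}
Assume \eqref{hyp}. Fix $\Lambda\ge1$ and put $R=\Lambda\sqrt T$. For large $i$, there is a normal field $u$ on $\Cy\cap B_{2R}$ whose graph lies in $M_0$ and agrees with $M_0$ in $B_{3R/2}$. It satisfies
\[
\sup\big(|u|/\jx+|\nabla u|+|\nabla^2u|\big)\to0,\qquad \int_{\Cy\cap B_{2R}}|\nabla_yu|^2\rho\le C\sigma^{1/16}.
\]
\end{lemma}

\begin{proof}
By \eqref{speed}, $\|M_\tau-M_0\|_*\le\sigma^{1/3}$ on $[-T,0]$. Hence $d_{\R^m}(M_\tau)\le C\sigma^{1/3}$. For fixed $g\in C^2_c(B_\varrho)$ and $y'\in\R^m$ with $|y'|\le\frac12\sqrt T$, integration along the segment to $y'$ gives
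\begin{equation}\label{translate}
\Big|\int\big(g(X-y')-g(X)\big)dM_\tau\Big|\le C_g|y'|e^{(|y'|+\varrho)^2}\sigma^{1/3}\to0 .
\end{equation}

Take any sequence of points $(x,y)\in B_{3R}$, and consider the unrescaled flows
\[
N_t=\sqrt{-t}\,M_{-\log(-\jx^2t)}-y/\jx,\qquad t\le-\jx^{-2}.
\]
By \eqref{translate}, $N_t\to\sqrt{-t}\,\Cy$ for each $t\le-36\Lambda^2$.

This convergence persists up to the last time. Indeed, suppose that it holds up to some $t<0$. The Gaussian area ratios of $\sqrt{-t}\,\Cy$ are less than $1+\epsilon_0/2$ at all centers and all scales up to $c\sqrt{-t}$. By monotonicity and the regularity theorem, every subsequential limit is smooth, proper and of bounded curvature on compact subintervals of $(t,t+c^2|t|)$. Complete flows of bounded curvature are determined by their initial data \cite{CY}, so the limit remains $\mathcal M_\Cy$. We repeat this on overlapping intervals. If $\jx\to\infty$, the regularity theorem also gives uniform estimates up to the last time away from the axis, because $\mathcal M_\Cy$ has no singular points there at time zero.

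At $t=-\jx^{-2}$, we find that $(M_0-y)/\jx$ and $\Cy/\jx$ have the same smooth multiplicity one subsequential limits near $(x/\jx,0)$. Since the points were arbitrary, this gives $u$ and the first estimate. It also shows that $M_0\cap B_{2R}$ has bounded curvature derivatives and a tubular neighborhood of fixed width.

Let $\pi$ be the nearest point projection to $M_0$, let $e\in\R^m$ be a unit vector, and put $\varrho^2=T/2$. Take $g=\zeta\,\langle X-\pi(X),e\rangle$. Here $\zeta\ge0$ is a cutoff that equals one on $M_0\cap B_\varrho$ and is supported in the tubular neighborhood and in $B_{\varrho+1}$. Then $\|g\|_{C^2}\le C$, and $\partial_eg=\zeta|e^\perp|^2$ on $M_0$. Therefore
\[
\int_{B_\varrho}|e^\perp|^2dM_0\le Ce^{(\varrho+1)^2}\sigma\le\sigma^{1/3}.
\]
As $e+\partial_eu$ is tangent to $M_0$, we have $|\partial_eu|\le C|e^\perp|$. This controls the required integral over $\Cy\cap B_{0.9\varrho}$. The rest is at most $Ce^{-\varrho^2/8}=C\sigma^{1/16}$.
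\end{proof}

\section{The comparison surfaces}\label{comparison}

For $l=0,2$, let $C^l_\beta$ be the conically weighted $C^{l,1/2}$ space of normal fields on $\Sigma$ with growth $\jx^\beta$. Thus each derivative lowers the growth by one power. If $\Sigma$ is closed, this is the usual H\"older space. Integration by parts with $\mathcal L|x|^2=2k-|x|^2$ gives
\begin{equation}\label{hardy}
\int_\Sigma|x|^2w^2\rho\le\int_\Sigma(4kw^2+16|\nabla w|^2)\rho .
\end{equation}
In particular, $L_\Sigma$ has discrete spectrum. The following estimate adapts arguments of \cite{KKM,CS}; see also \cite[Section~4]{Gh}.

\begin{lemma}\label{linear}
Let $j\ge0$ and $\beta\ge1$. If $v\in H^1(\Sigma)$ and $(L_\Sigma-j/2)v=g\in C^0_{\beta-2}$, then
\[
\|v\|_{C^2_\beta}\le C\big(\|g\|_{C^0_{\beta-2}}+\|v\|\big).
\]
\end{lemma}

\begin{proof}
Normalize the sum on the right to be one. Elliptic estimates give the bound on compact sets. Put $c=\frac{1-j}2+|A|^2$ and $h=\jx^\beta-\jx^{\beta-1}$. Outside a large ball,
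\[
(\mathcal L+c)h=\tfrac{1-j-\beta}2h-\tfrac12\jx^{\beta-1}+O(\jx^{\beta-2})\le-\tfrac14\jx^{\beta-1}.
\]
Kato's inequality gives $(\mathcal L+c)|v|\ge-|g|$. For large $C$, the function $w=(|v|-Ch)_+$ on the exterior of the ball vanishes near its boundary. Testing with $w$ gives $\int|\nabla w|^2\rho\le\int w^2\rho$. If the ball is large enough, \eqref{hardy} forces $w=0$. So $|v|\le C\jx^\beta$.

The field $\hat v=(-t)^{(1-j)/2}v(\cdot/\sqrt{-t})$ solves the linearized mean curvature flow equation on $\sqrt{-t}\,\Sigma$, with source $\hat g=-(-t)^{-(1+j)/2}g(\cdot/\sqrt{-t})$. In the annulus $\frac12<|x|<4$, this flow is uniformly smooth up to time zero. Over the time interval $[-1,t]$, both $|\hat v|$ and the spatial H\"older norm of $\hat g$ are bounded there by $C(-t)^{(1-j-\beta)/2}$. The interior Schauder estimate in the space variables \cite{Br} gives the same bound for $\|\hat v(t)\|_{C^{2,1/2}}$ on $1<|x|<3$, when $t\ge-\frac12$. It applies since the system has scalar principal part. Scaling back proves the lemma.
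\end{proof}

Let $\mathcal H_j$ be the space of Hermite polynomials of degree $j$ in $y$. The $L^2$ kernel of $L$ is the finite dimensional space $\mathcal K=\mathcal K_0\oplus\mathcal K_1$, where
\[
\mathcal K_0=\ker L_\Sigma,\qquad \mathcal K_1=\bigoplus_{j\ge1}\ker(L_\Sigma-j/2)\otimes\mathcal H_j .
\]
By Lemma~\ref{linear}, these eigenspaces of $L_\Sigma$ lie in $C^2_1$. Let $\Pi$ be the orthogonal projection to $\mathcal K$. Fix a compactly supported cutoff $\chi_0(x)\ge0$ such that $\int\chi_0|b|^2\rho>0$ for all nonzero $b\in\mathcal K$. For compactly supported $w\in H^2$ and $b\in\mathcal K$,
\begin{equation}\label{coercive}
\|w\|_{H^2}+|b|\le C\big(\|Lw+\chi_0b\|+|\Pi w|\big).
\end{equation}
To see this, pair $Lw+\chi_0b$ with $b$ to bound $|b|$. The spectral gap then bounds $w$ in $H^1$. The weighted Bochner formula bounds $\nabla^2w$, since $A$, $\nabla A$ and $A(X^T,\cdot)$ are bounded.

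For $g\in L^2$, there are unique $\mathcal Gg\perp\mathcal K$ and $\mathcal Bg\in\mathcal K$ with
\[
L\mathcal Gg+g=\chi_0\mathcal Bg .
\]
Both operators respect the Hermite decomposition. Let $\mathcal P_D$ denote the polynomials in $y$ of degree at most $D$. By Lemma~\ref{linear}, $\mathcal G$ is bounded from $C^0_{\beta-2}\otimes\mathcal P_D$ to $C^2_\beta\otimes\mathcal P_D$ for all $\beta\ge1$.

\begin{prop}\label{surfaces}
There are integers $\ell,q\ge1$, depending only on $\Cy$, with the following property. For every $J\ge1$ and all $(\xi,a)$ in a neighborhood of zero in $\mathcal K_0\oplus\mathcal K_1$, there are a normal field $U$ on $\Cy$, a vector $b_J\in\mathcal K$ and a number $f_J$ such that:
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\Pi U=\xi+a$, and $|U|/\jx+|\nabla U|+|\nabla^2U|\le C|\xi|+C|a|(1+|X|)^C$.
\item If $R\ge2$ and $|a|R^C\le C^{-1}$, then on $\Cy\cap B_R$,
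\[
|\Phi(U)-\chi_0b_J|\le C'|a|^JR^{C'}.
\]
Moreover, the graph $\Gamma_R$ of $U$ over this set satisfies
\[
|F(\Gamma_R)-F(\Cy)-f_J|\le C'R^{C'}\big(|a|^J+e^{-R^2/4}\big).
\]
\item $|f_J|\le C|b_J|^{1+1/\ell}+C|a|^{J/(\ell q)}$.
\end{enumerate}
The neighborhood and the constants $C,C'$ may depend on $J$.
\end{prop}

\begin{proof}
We first solve
\begin{equation}\label{formal}
\hat U=\xi+a+\mathcal GQ(\hat U),\qquad \hat U=\sum_\alpha a^\alpha U_\alpha(\xi),
\end{equation}
as a formal power series in $a$. By Lemma~\ref{operator}, $Q$ is analytic from a neighborhood of zero in $C^2_1$ to $C^0_{-1}$. The implicit function theorem gives an analytic germ $U_0(\xi)\in C^2_1$ with $U_0(0)=0$.

For $\alpha\ne0$, the equation expresses $(I-\mathcal GDQ(U_0))U_\alpha$ in terms of coefficients of lower order. By induction, that expression is an analytic germ in $\xi$ with values in some $C^2_\beta\otimes\mathcal P_D$. By Lemma~\ref{operator}, $\mathcal GDQ(U_0)$ preserves this space and has norm $O(|\xi|)$ on it. So $U_\alpha$ is an analytic germ with values in the same space.

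Let $\mathcal O=\R\{\xi\}[[a]]$ be the ring of formal series in $a$ whose coefficients are analytic germs in $\xi$. No common radius of convergence is required. Put $b=\mathcal BQ(\hat U)$. Its components lie in $\mathcal O$ and vanish at zero, and \eqref{formal} gives
\[
\Phi(\hat U)=\chi_0b,\qquad\Pi\hat U=\xi+a .
\]
Define $f$ by expanding the Gaussian area density of the graph of $\hat U$ in powers of $a$, integrating each coefficient over $\Cy$, and subtracting $F(\Cy)$. For small complex $\xi$, each coefficient is bounded by a polynomial times $e^{-|X|^2/8}$. Hence $f\in\mathcal O$, and $f(0)=0$.

The first variation formula holds coefficient by coefficient, because the boundary terms have Gaussian decay. It expresses each first derivative of $f$ as an integral that is linear in $\Phi(\hat U)=\chi_0b$. So these derivatives lie in the ideal $I\subset\mathcal O$ generated by the components of $b$. By Lemma~\ref{algebra}, there is an identity
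\begin{equation}\label{integral}
f^{\ell q}+\sum_{j=1}^qc_jf^{\ell(q-j)}=0,\qquad c_j\in I^{(\ell+1)j}.
\end{equation}
This fixes $\ell$ and $q$.

Now let $U$, $b_J$ and $f_J$ be the truncations of $\hat U$, $b$ and $f$ at degree $J$ in $a$. Part (i) is immediate. Part (ii) is Taylor's theorem, since the coefficients grow polynomially and $\rho(X+U)\le C\rho(X)$ by \eqref{weight}. Finally, write each $c_j$ in terms of the generators of $I$, and truncate the finitely many series in \eqref{integral}. Near zero we obtain
\[
|f_J|^{\ell q}\le C\sum_{j=1}^q|b_J|^{(\ell+1)j}|f_J|^{\ell(q-j)}+C|a|^J,
\]
which implies (iii).
\end{proof}

\section{{\L}ojasiewicz inequalities}\label{loj}

We begin with shrinking cylinders. It is essential that $\theta$ below does not depend on $K$.

\begin{prop}\label{flat}
For each shrinking cylinder $\Cy$, there is $\theta\in(0,\frac12]$ with the following property. Assume \eqref{hyp}, and assume that $\|\phi\|\le\sigma$ on $M_0$. Then for every integer $K\ge1$ and all large $i$,
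\[
|F(M_0)-F(\Cy)|\le\|\phi\|^{1+\theta}+\sigma^K .
\]
\end{prop}

\begin{proof}
Let $R^2=16KT$, so that $e^{-R^2/8}=\sigma^{2K}$. Call a quantity \emph{negligible} if it is at most $\sigma^{2K-o(1)}$. Take $u$ from Lemma~\ref{graphical}, and let $\chi$ be a cutoff between $B_R$ and $B_{R+1}$. Write $\Pi(\chi u)=\xi+a$. Then $\xi\to0$. Since $\mathcal K_1$ is orthogonal to the fields independent of $y$, the Gaussian Poincar\'e inequality in $y$ gives
\[
|a|\le C\|\nabla_y(\chi u)\|\le C\sigma^{1/32}.
\]
Apply Proposition~\ref{surfaces} with $J=64K\ell q$. Then $|U|/\jx+|\nabla U|+|\nabla^2U|\to0$ uniformly on $B_{R+1}$, and the errors in (ii) and (iii) are negligible.

Put $w=\chi(u-U)$. Then $\Pi w=\Pi((1-\chi)U)$ is negligible. Up to a field of negligible $L^2$ norm,
\[
Lw+\chi_0b_J=\chi\Phi(u)-\chi\big(Q(u)-Q(U)\big).
\]
By Lemma~\ref{operator}, the norm of the last term is at most $o(1)\|w\|_{H^2}$ plus a negligible quantity. Since $|u|=o(R)$, \eqref{weight} gives $\|\chi\Phi(u)\|\le\sigma^{-o(1)}\|\phi\|$. From \eqref{coercive} we conclude that
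\[
\|w\|_{H^2}+\|Lw\|+|b_J|\le\omega,\qquad\text{where }\omega=\sigma^{-o(1)}\big(\|\phi\|+\sigma^{2K}\big).
\]

It follows that $\Phi(U+sw)$ has $L^2$ norm at most $C\omega$ on $B_{R+1}$ for $0\le s\le1$. By the first variation formula and \eqref{weight}, the Gaussian areas of the graphs of $U$ and $U+w$ over $\Cy\cap B_{R+1}$ differ by at most $C\omega^2$. The second graph agrees with $M_0$ in $B_{R-1}$, and both have negligible Gaussian area outside that ball. By (ii) and (iii),
\[
|F(M_0)-F(\Cy)|\le C\omega^{1+1/\ell}+\sigma^{2K-o(1)}.
\]
Since $\|\phi\|\le\sigma$, the claim follows with $\theta=1/(2\ell)$.
\end{proof}

For static cylinders a weaker inequality is enough. It is a Gaussian version of the slicing estimate of Simon \cite{S95}. Write $X=(x,y)$ with $y\in\R^l$, let $e_1,\dots,e_l$ be an orthonormal basis of $\R^l$, and put
\[
\zeta=|X^\perp|^2+\sum_j|e_j^\perp|^2 .
\]

\begin{prop}\label{static}
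For each static cylinder $S=C^k\times\R^l$, there is $\theta>0$ with the following property. Let integral varifolds $M^i$ with bounded area ratios converge to $S$, smoothly and with multiplicity one on compact subsets of $\{x\ne0\}$. Suppose that
\[
\sigma_i^2:=\|\phi\|^2+\int\zeta e^{-|X|^2/3}dM^i\le1 .
\]
Then $|F(M^i)-F(S)|\le C\sigma_i^{1+\theta}$ for large $i$, with $C$ independent of $i$.
\end{prop}

\begin{proof}
We first move the Gaussian weight to the smooth region. Write $r=|x|$ and $\rho=\rho_k(r)\rho_l(y)$, where $\int\rho_l=1$. Choose $g\in C_c^\infty(1,2)$ with $\int_0^\infty(\rho_k-g)r^{k-1}dr=0$, and put
\[
\psi(r)=r^{-k}\int_0^r(\rho_k-g)s^{k-1}ds .
\]
Then $k\psi+r\psi'=\rho_k-g$ and $|\psi|+|\psi'/r|\le C\rho_k$. Choose a radial $h\in C_c^\infty(\R^l)$ of integral one. The same formula gives a radial vector field $Y$ on $\R^l$ with $\operatorname{div}Y=\rho_l-h$. If $l=0$, take $h=1$ and $Y=0$.

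Let $V=\psi\rho_lx+gY$. On $M=M^i$ we have $|x^\perp|^2\le C(1+|y|^2)\zeta$, and
\[
\operatorname{div}_Mx=k+\sum_j|e_j^\perp|^2,\qquad|x^T|^2=r^2-|x^\perp|^2,\qquad x^T\cdot e_j=-x^\perp\cdot e_j^\perp .
\]
Together with $H=\phi-X^\perp/2$, these give
\[
|\operatorname{div}_MV-(\rho-gh)|+|H\cdot V|\le C\big(|\phi|^2+(1+|X|)^C\zeta\big)\rho .
\]
Since $\zeta\le|X|^2+l$, H\"older's inequality bounds the integral of the right side by $C\sigma_i^{4/3}$. The first variation formula therefore gives
\[
\Big|F(M)-\int gh\,dM\Big|\le C\sigma_i^{4/3}.
\]

Let $\Gamma_{r,y}$ be the slice of $M$ at $(r,y)$, rescaled to the unit sphere. On the support of $gh$, these slices converge smoothly to the link $\Gamma$ of $C$. The Jacobian of $(r,y)$ on $M$ is $1+O(\zeta)$. By the coarea formula,
\[
F(M)-F(S)=\iint g(r)h(y)r^{k-1}\big(|\Gamma_{r,y}|-|\Gamma|\big)\,dr\,dy+O(\sigma_i^{4/3}).
\]
If $k=1$, the integrand vanishes. Suppose that $k\ge2$. The normal space of a slice within $M$ is spanned by $X^T$ and the $e_j^T$. Also $A(X^T,\cdot)=-\nabla X^\perp$ and $A(e_j^T,\cdot)=-\nabla e_j^\perp$. So the mean curvature $H_{r,y}$ of $\Gamma_{r,y}$ in the sphere is bounded by a constant times the local $C^1$ norms of $H$, $X^\perp$ and the $e_j^\perp$. By interpolation, these are at most $C_\epsilon\sigma_i^{1-\epsilon}$ for every $\epsilon>0$. The {\L}ojasiewicz-Simon inequality \cite{S83} provides $\theta_0=\theta_0(\Gamma)>0$ with
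\[
\big||\Gamma_{r,y}|-|\Gamma|\big|\le C\sup|H_{r,y}|^{1+\theta_0}.
\]
This proves the claim for every $\theta<\min\{\theta_0,\frac13\}$.
\end{proof}

\begin{cor}\label{countable}
The Gaussian areas of shrinking and static cylinders form a countable set.
\end{cor}

\begin{proof}
Fix the type of cylinder, the dimension of the axis and an area bound. These cylinders form a separable metric space, so it suffices to show that $F$ is locally constant on it. Along a convergent sequence of shrinking cylinders, Proposition~\ref{flat} applies with every choice of $\sigma_i\to0$. Hence $F$ is eventually equal to its limit. For static cylinders, align the axes and apply Proposition~\ref{static} with $\sigma_i=0$.
\end{proof}

\section{The main argument}\label{argument}

Let $M_\tau$ be the rescaled flow about $\bp=(0,0)$. After a dilation, it is defined for $\tau\ge0$. Put $E(\tau)=F(M_\tau)-\Theta(\bp)$, and extend $E$ to $\tau<0$ by the constant $E(0)+1$. We use the averaged excess
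\[
\E(\tau)=\int_0^\infty e^{-s}E(\tau-s)\,ds,\qquad\delta=(\E-E)^{1/2}.
\]
It is positive and tends to zero, and $\E'=-\delta^2$ almost everywhere. Since $E$ is nonincreasing,
\begin{equation}\label{memory}
E(\tau-s)\le e^s\E(\tau),\qquad E(\tau-1)-E(\tau)\le e\,\delta(\tau)^2 .
\end{equation}

\begin{prop}\label{criterion}
Let $\Cy=\Sigma\times\R^m$ be a shrinking cylinder. Suppose that for some $K_0\ge1$ and some sequence $\tau_i\to\infty$,
\[
M_{\tau_i}\to\Cy\qquad\text{and}\qquad d(M_{\tau_i})^{K_0}\le\E(\tau_i).
\]
Then $\|M_\tau-\Cy\|_*\le C\tau^{-\theta/(1-\theta)}$ for large $\tau$, with $\theta$ as in Proposition~\ref{flat}.
\end{prop}

\begin{proof}
Let $\gamma=\theta/(1+\theta)$, and fix an integer $K>\max\{K_0,1/\gamma\}$. Call $\tau$ \emph{good} if
\[
\|M_\tau-\Cy\|_*\le\eta\qquad\text{and}\qquad d(M_\tau)^K\le\E(\tau).
\]
We claim that, if $\eta$ is small and $\tau_*$ is large, then
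\begin{equation}\label{gradient}
\E(\tau)\le10\,\delta(\tau)^{1+\theta}\qquad\text{at every good }\tau\ge\tau_* .
\end{equation}
Otherwise, take a sequence of counterexamples $\tau\to\infty$ with $\eta\to0$. Choose $\tau'\in[\tau-1,\tau]$ with $\|\phi\|^2\le e\,\delta(\tau)^2$, and put $\sigma=\E(\tau)^{1/(2K)}$. By \eqref{memory} and \eqref{speed},
\[
E(\tau'-\log(1/\sigma))\le e\sigma^{2K-1},\qquad d(M_{\tau'})+\|\phi\|\le C\sigma^2 .
\]
The first bound also shows that $\tau'\ge\log(1/\sigma)$. So Proposition~\ref{flat} applies to the flows shifted by $\tau'$. With the exponent $4K$, it gives
\[
E(\tau)\le E(\tau')\le e\,\delta(\tau)^{1+\theta}+\E(\tau)^2 .
\]
As $\E=E+\delta^2$, this implies \eqref{gradient}, a contradiction.

At good times, \eqref{gradient} gives $\delta\le-C(\E^\gamma)'$. Suppose that $a\ge\tau_*$ and that all times in $(a+1,b)$ are good. Apply \eqref{speed} and \eqref{memory} along the chain $a,a+h,a+h+1,\dots,b$, and average over $h\in[0,1]$. This gives
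\begin{equation}\label{length}
\|M_a-M_b\|_*\le C\E(a)^{1/2}+C\int_a^b\delta\le C\E(a)^\gamma .
\end{equation}

We now argue backward from $\tau_i$. Suppose that some time after $\tau_*$ is not good. For large $i$, choose a time $a\in[\tau_*,\tau_i]$ that is not good, such that all times in $(a+1,\tau_i)$ are good. If $\tau_*$ was chosen large enough, \eqref{length} gives $\|M_a-\Cy\|_*\le\eta$. Hence $d(M_a)>\E(a)^{1/K}$. Since $\gamma>1/K$, we may also assume that $\tau_*$ is so large that
\[
d(M_{\tau_i})\ge\E(a)^{1/K}-C\E(a)^\gamma\ge\tfrac12\E(a)^{1/K}\ge\tfrac12\E(\tau_i)^{1/K}.
\]
For large $i$, this contradicts $K>K_0$. So every $\tau\ge\tau_*$ is good. Integrating \eqref{gradient} gives $\E\le C\tau^{-(1+\theta)/(1-\theta)}$. The result follows from \eqref{length} with $b=\tau_i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{point}]
Put $\tau_i=-2\log r_i$ and $\epsilon_i=\E(\tau_i)$. We verify the hypothesis of Proposition~\ref{criterion}. If $m=0$, then $d=0$, so assume that $m\ge1$.

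(a) After multiplying $r_i$ by a constant, we have $|Z_{ij}|\le1$ and $|s_{ij}|\le\frac18$. Let $\bq$ be $\bp$ or one of the given points. Use \eqref{transfer} and \eqref{memory} with $\lambda=\epsilon_i^{-1/3}$. Since $\Theta(\bq)\ge\Theta(\bp)$,
\[
W(\bq,r_i)\le\Theta(\bq,2r_i)-\Theta(\bp)\le\lambda^2\epsilon_i+C/\lambda\le C\epsilon_i^{1/3}.
\]
By \eqref{split2} and linear independence, $d(M_{\tau_i})\le C\epsilon_i^{1/6}$.

(b) We express the second order obstruction of \cite{Zh} as an integral identity. Choose a slice $M^i$ at a time in $[\tau_i-1,\tau_i]$ with $\|\phi\|^2\le e\epsilon_i$. Let $v$ be a unit vector, and put $P=|X|^2-2n$ and $P_v=\langle X,v\rangle^2-2$. On $M^i$,
\[
\mathcal LP=-P+2X\cdot\phi,\qquad\mathcal LP_v=-P_v-2|v^\perp|^2+2\langle X,v\rangle\langle\phi,v\rangle .
\]
Since $\int(P\mathcal LP_v-P_v\mathcal LP)\rho=0$, we get
\begin{equation}\label{radial}
\Big|\int|v^\perp|^2P\rho\,dM^i\Big|\le C\|\phi\| .
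\end{equation}
Let $\kappa_i^2\to0$ be the $m$th smallest eigenvalue of the quadratic form $\|v^\perp\|^2$, with unit eigenvector $v_i$. We claim that $\kappa_i^2\le C\|\phi\|$ for large $i$.

If not, pass to a subsequence with $\|\phi\|=o(\kappa_i^2)$, and put $w_i=v_i^\perp/\kappa_i$. By \eqref{radial}, $\int|w_i|^2|X|^2\rho\to2n$. Also $\int w_i\rho=\kappa_iv_i\to0$. On compact sets $M^i\to\Cy$ smoothly, and the Codazzi equation gives $(L-\frac12)v^\perp=-\nabla_{v^T}\phi$. So the $w_i$ are locally bounded in $H^1$. They subconverge to a normal field $w$ on $\Cy$ with
\[
\|w\|=1,\qquad Lw=\tfrac12w,\qquad\int w\rho=0,\qquad\int|w|^2P\rho\le0 .
\]
On the round cylinder, this eigenspace is spanned by the translations and the fields $y_jH$. The third condition forces $w=\langle c,y\rangle H$ for some $c\in\R^m$. But then $\int|w|^2P\rho=4$, a contradiction.

By \eqref{firstvar}, $d(M^i)\le C\kappa_i$. The claim and \eqref{speed} now give $d(M_{\tau_i})\le C\epsilon_i^{1/4}$.
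\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $m=0$, the result follows from Lemma~\ref{structure} and Theorem~\ref{point}(a). Let $m\ge1$.

Consider first the points at which no tangent flow is invariant along an $m$-plane, or is a stationary cone invariant along a subspace of dimension at least $m-2$. By White's stratification \cite{W97}, they form a set of dimension at most $m-1$, which is countable if $m=1$. At every other point of $\mathcal S_m$, some tangent flow is a shrinking or static cylinder, by Lemma~\ref{structure}. (For $m=1$, stationary cones do not occur, since their flows have singular sets of dimension at least two.) By Corollary~\ref{countable}, it therefore suffices to treat the points of one fixed density $\Theta>1$.

Suppose that $m=1$, and that $\bp\in\mathcal S_1$ has density $\Theta$ and is a limit of other points of density $\Theta$. Rescale at a fixed large multiple of their distance from $\bp$, so that they subconverge to $(Z,s)\ne0$. By \eqref{spine}, $s=0$ and the tangent flow is invariant along $Z$. Lemma~\ref{structure} and Theorem~\ref{point}(a) give uniqueness at $\bp$. So the exceptional points of density $\Theta$ are isolated from each other, and there are countably many.

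Now let $m\ge2$. Let $\mathcal N$ be the set of points of density $\Theta$ at which the tangent flow is not unique and no tangent flow is bad. By Lemma~\ref{structure}, it contains the exceptional points of density $\Theta$. It is a Borel set, since the last condition says that the rescaled flow eventually stays a positive distance from a closed set. Suppose that $\dim\mathcal N>m-1$. By Frostman's lemma \cite{Ho}, there are $\kappa>0$ and a probability measure $\nu$, supported on a compact set $\mathcal Z\subset\mathcal N$, that gives mass at most $Cr^{m-1+3\kappa}$ to every parabolic ball of radius $r$. We will show that the tangent flow is unique $\nu$-almost everywhere, which is a contradiction.

\smallskip
\emph{Step 1: The measure is spread out at many scales.}
Let $\varrho$ be the reciprocal of a large integer, depending only on $N$ and $\kappa$. The \emph{cubes of generation $j$} form the standard grid with side $\varrho^j$ in space and $\varrho^{2j}$ in time. Let $\mathcal Q_j(\bp)$ be the cube that contains $\bp$. Each cube $\mathcal Q$ has $\varrho^{-N-2}$ children. Call a child \emph{heavy} if its mass is at least $\varrho^{N+3}\nu(\mathcal Q)$. Call $\mathcal Q$ \emph{spread} if it has positive mass and more than $\varrho^{-(m-1+\kappa)}$ heavy children.

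We use local entropy averages, as in \cite{HS}. Let $h(\mathcal Q)$ be the Shannon entropy of the distribution of mass among the children of $\mathcal Q$. It is at most $(N+2)\log(1/\varrho)$. The children that are not heavy carry at most a fraction $\varrho$ of the mass. So, if $\mathcal Q$ is not spread,
\[
h(\mathcal Q)\le\log2+\big(m-1+\kappa+(N+2)\varrho\big)\log\frac1\varrho\le(m-1+2\kappa)\log\frac1\varrho .
\]
The random variables $\log\big(\nu(\mathcal Q_j)/\nu(\mathcal Q_{j+1})\big)-h(\mathcal Q_j)$ are martingale differences with uniformly bounded variance. Their averages therefore tend to zero almost surely. By the Frostman bound,
\[
\liminf_{J\to\infty}\frac1J\sum_{j<J}h(\mathcal Q_j(\bp))\ge(m-1+3\kappa)\log\frac1\varrho
\]
for $\nu$-almost every $\bp$. For such $\bp$, the set of $j$ for which $\mathcal Q_j(\bp)$ is spread has positive lower density.

\smallskip
\emph{Step 2: An inequality at spread scales.}
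Put $r_j=4N\varrho^j$. For large $j$, define
\[
E_j(\bp)=\Theta(\bp,r_j)-\Theta,\qquad w_j(\bp)=W(\bp,r_j)+\frac1{\nu(\mathcal Q_j(\bp))}\int_{\mathcal Q_j(\bp)}W(\bq,r_j)\,d\nu(\bq).
\]
We claim that for each $\bp\in\mathcal Z$ there is $\beta\in(1,2)$ such that
\begin{equation}\label{spread}
E_j(\bp)^\beta\le w_j(\bp)\qquad\text{whenever $j$ is large and $\mathcal Q_j(\bp)$ is spread.}
\end{equation}

Otherwise, there is a sequence of spread scales with $w_j<E_j^{\beta_j}$ and $\beta_j\to2$. In each heavy child, choose a point $\bq\in\mathcal Z$ with $W(\bq,r_j)\le\varrho^{-N-3}w_j$. Rescale about $\bp$ at scale $r_j$. Lemma~\ref{split} applies to the chosen points. Along a subsequence, the flows converge to a tangent flow $\mathcal M_S$, and the cubes and the chosen points converge as well. Let $\Lambda\subset\R^N\times\R$ be the linear span of the limit points. It meets the closures of more than $\varrho^{-(m-1+\kappa)}$ children of the limit cube.

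Call a subspace horizontal if it lies in $\{t=0\}$. A horizontal subspace of dimension $l$ meets the closures of at most $C(N)\varrho^{-l}$ children. Any other subspace of dimension $l$ is the orthogonal sum of a horizontal subspace and a line, and so it meets at most $C(N)\varrho^{-l-1}$ of them. We take $\varrho$ so small that $\varrho^{-\kappa}>C(N)$. This leaves two cases.

In the first case, $\Lambda$ is horizontal and $\dim\Lambda\ge m$. By \eqref{spine} and Lemma~\ref{structure}, $S$ is a shrinking cylinder with an $m$-dimensional axis. Theorem~\ref{point}(a) then contradicts $\bp\in\mathcal N$.

In the second case, $\Lambda$ is not horizontal and $\dim\Lambda\ge m-1$. By \eqref{spine}, $S$ is a stationary cone invariant along the spatial projection of $\Lambda$. By Lemma~\ref{structure}, $S=C\times\R^{m-2}$ is a static cylinder, and hence $\Lambda=\R^{m-2}\times\R$. For large $j$, bounded linear combinations of the chosen points therefore give vectors
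\[
(e_1,0),\ \dots,\ (e_{m-2},0),\ (v,1),
\]
where the $e_l$ are orthonormal and converge to a basis of the axis, and $v$ is orthogonal to them. By linearity, \eqref{split1} and \eqref{split2} hold for these vectors with $W$ replaced by $Cw_j$. Since $S$ is not invariant in any direction orthogonal to its axis, \eqref{split2} gives $|v|\le Cw_j^{1/2}$.

By \eqref{split1} and $X^\perp=2\phi-2H$, there is now a time $\tau\in[-1,0]$ at which
\[
\|\phi\|^2+\int\Big(|X^\perp|^2+\sum_l|e_l^\perp|^2\Big)e^{-|X|^2/3}dM_\tau\le Cw_j .
\]
After rotations tending to the identity, Proposition~\ref{static} applies to these slices. It gives
\[
E_j\le F(M_\tau)-F(S)\le Cw_j^{(1+\theta)/2}\le CE_j^{\beta_j(1+\theta)/2}.
\]
This is impossible, because $0<E_j\to0$ and $\beta_j\to2$. So \eqref{spread} holds.

\smallskip
\emph{Step 3: Summation.}
For $l\ge1$, define
\[
G_l(\bp)=\sum_j\frac1{\nu(\mathcal Q_j(\bp))}\int_{\mathcal Q_j(\bp)}W(\bq,r_j)\,\mathbf 1_{\{\Theta(\bq,2r_j)-\Theta\le2^{1-l}\}}\,d\nu(\bq).
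\]
The intervals $(r_j/2,2r_j)$ are disjoint, so $\int G_l\,d\nu\le2^{1-l}$. By the Borel-Cantelli lemma, $G_l(\bp)\le l^22^{-l}$ for $\nu$-almost every $\bp$ and all large $l$. Fix such a point $\bp$ that also satisfies the conclusion of Step 1. If some $E_j(\bp)$ vanishes, the rescaled flow is eventually constant, and we are done. Otherwise, let $J_l\to\infty$ be the first $j$ with $E_j(\bp)\le2^{-l}$.

Let $l$ be large and $J_l+l\le j<J_{l+1}$. By \eqref{transfer} with $\lambda=\varrho^{-l}$, every $\bq\in\mathcal Z\cap\mathcal Q_j(\bp)$ satisfies $\Theta(\bq,2r_j)-\Theta\le2^{1-l}$. Hence the sum of $w_j(\bp)$ over these $j$ is at most $2^{1-l}+l^22^{-l}$. By \eqref{spread}, each spread scale contributes at least $2^{-(l+1)\beta}$ to this sum. So $[J_l,J_{l+1})$ contains at most $Cl^22^{(\beta-1)l}$ spread scales. Since spread scales have positive lower density,
\[
J_{l+1}\le Cl^22^{(\beta-1)l}.
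\]
By \eqref{speed}, the part of the rescaled flow between the scales $r_{J_l}$ and $r_{J_{l+1}}$ has $\|\cdot\|_*$-diameter at most
\[
2^{-l}+C\big(J_{l+1}2^{-l}\big)^{1/2}\le Cl\,2^{-(2-\beta)l/2}.
\]
This is summable in $l$. So the rescaled flow about $\bp$ converges, contrary to $\bp\in\mathcal N$.
\end{proof}

\section{Appendix}

We prove the form of the {\L}ojasiewicz gradient inequality that was used in Proposition~\ref{surfaces}. For convergent series it is classical. Recall that $h$ lies in the integral closure $\overline I$ of an ideal $I$ if $h^q+\sum_{j=1}^qc_jh^{q-j}=0$ for some $q$ and some $c_j\in I^j$. We use four standard facts.
\begin{enumerate}
\item If $A\to A'$ is faithfully flat, then $\overline{IA'}\cap A=\overline I$ \cite[Section~1.6]{HuS}.
\item Let $\Bbbk$ be a field of characteristic zero. If $f\in\Bbbk[[z]]$ and $f(0)=0$, then $f$ is integral over the ideal generated by the $z_j\partial_jf$ \cite[Section~7.1]{HuS}.
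\item A nonzero proper ideal $I$ of a Noetherian domain has finitely many Rees valuations $v$. They satisfy $v(I)>0$, and $h\in\overline{I^j}$ if and only if $v(h)\ge jv(I)$ for all of them \cite[Chapter~10]{HuS}.
\item A prime ideal $\mathfrak p\subset\R[[z]]$ of height $c$ contains $c$ elements whose Jacobian matrix has rank $c$ modulo $\mathfrak p$ \cite[Section~30]{Ma}.
\end{enumerate}

\begin{lemma}\label{algebra}
Let $f\in\mathcal O=\R\{\xi\}[[a]]$ with $f(0)=0$. Let $I$ be a proper ideal that contains all first derivatives of $f$. Then $f^\ell\in\overline{I^{\ell+1}}$ for some $\ell\ge1$.
\end{lemma}

\begin{proof}
The ring $\mathcal O$ is Noetherian and local, with completion $A=\R[[z]]$, where $z=(\xi,a)$. By (1), we may work in $A$. We may assume that $f\ne0$. By (3), it suffices to prove that $v(f)>v(I)$ for each Rees valuation $v$ of $I$.

Let $\mathfrak p=\{h\in A:v(h)>0\}$, and let $c$ be its height. Then $I\subset\mathfrak p$, and $f\in\mathfrak p$ by (2). By (4), after reordering the variables, there are $g_1,\dots,g_c\in\mathfrak p$ and $A_{\mathfrak p}$-linear combinations $D_1,\dots,D_c$ of $\partial_1,\dots,\partial_c$ with $D_ig_j=\delta_{ij}$. The $g_j$ form a regular system of parameters of $A_{\mathfrak p}$. The $D_i$ commute, because their commutators are combinations of $\partial_1,\dots,\partial_c$ that annihilate every $g_j$.

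Let $\Bbbk$ be the residue field of $A_{\mathfrak p}$. The Taylor map
\[
h\longmapsto\sum_\alpha\frac{(D^\alpha h\bmod\mathfrak p)}{\alpha!}\,t^\alpha
\]
is a local homomorphism $A_{\mathfrak p}\to\Bbbk[[t_1,\dots,t_c]]$. It is the identity on residue fields and sends $g_j$ to $t_j$. It therefore identifies the completion of $A_{\mathfrak p}$ with $\Bbbk[[t]]$, and $D_j$ with $\partial/\partial t_j$. Since $D_jf\in IA_{\mathfrak p}$, facts (2) and (1) give $f\in\overline{\mathfrak pIA_{\mathfrak p}}$. Hence $v(f)\ge v(\mathfrak p)+v(I)>v(I)$.
\end{proof}

\end{document}
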